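# The null Penrose inequality via spacetime mean curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the null Penrose conjecture. If the outgoing past null hypersurface of a weakly outer trapped sphere $S_0$ is smooth and asymptotically flat, and the dominant energy condition holds along it, then its Bondi mass is at least $\sqrt{|S_0|/16\pi}$. No symmetry, smallness, vacuum or convexity assumption is made. We also prove the sharp analogue, with rigidity, for negative cosmological constant.

## 1. Introduction

### Setting and result

Let $S_0$ be a spacelike sphere in a four-dimensional spacetime. Suppose its outgoing past-directed normal null geodesics form a smooth hypersurface $\mathcal N=[0,\infty)\times S^2$. Let $\lambda$ be an affine parameter vanishing on $S_0$, put $k=\partial_\lambda$, and write $'=\partial_\lambda$. Let $\ell$ be the null normal of the level sets $S_\lambda$ with $\langle k,\ell\rangle=2$.

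The *null data* are the induced metrics $\gamma$, the one-forms $\zeta(X)=\frac12\langle\nabla_Xk,\ell\rangle$, and the expansion $\vartheta$ of $\ell$. Let $\theta$ and $\hat\chi$ be the trace and trace-free part of $\gamma'/2$, and let $\mathcal K$ be the Gauss curvature. The *spacetime mean curvature* $\mathcal H$ of Cederbaum and Sakovich [CS] is given by $\mathcal H^2=\theta\vartheta$.

The standard null constraint equations for the Einstein tensor $G$ are
$$
\begin{aligned}
G(k,k)&=\mathsf A:=-\theta'-\tfrac12\theta^2-|\hat\chi|^2,\\
G(k,\cdot)|_{TS_\lambda}&=\mathsf B:=\zeta'+\theta\zeta-\tfrac12d\theta+\operatorname{div}\hat\chi,\\
-G(k,\ell)&=\mathsf C:=2\mathcal K-2\operatorname{div}\zeta-2|\zeta|^2-\vartheta'-\theta\vartheta .
\end{aligned}\tag{1}
$$
With cosmological constant $\Lambda$, the dominant energy condition implies
$$\mathsf A\ge0,\qquad \mathsf C\ge2\Lambda,\qquad |\mathsf B|^2\le \mathsf A(\mathsf C-2\Lambda).\tag{2}$$

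Let $q$ be the unit round metric. We assume the expansions
$$\gamma=\lambda^2q+\lambda h+o_2(\lambda),\qquad \zeta=\frac{\zeta_1}{\lambda}+o(\lambda^{-1}),\qquad \vartheta+\frac{4\Lambda}{3\theta}=\frac2\lambda+\frac{\vartheta_1}{\lambda^2}+o(\lambda^{-2}).\tag{3}$$
The coefficients are smooth and norms refer to $q$. The subscript 2 means that the estimate survives up to two applications of $\lambda\partial_\lambda$ and $\nabla^q$. Thus $\theta=2/\lambda+\theta_1/\lambda^2+o_1(\lambda^{-2})$, with $\theta_1=-\frac12\operatorname{tr}_qh$.

For $\Lambda=0$ these are the expansions of Mars and Soria [MS2] in a Bondi frame. We control all second derivatives of the metric remainder, and we do not need their curvature conditions. The asymptotic shear, which is the trace-free part of $h$, is arbitrary.

Write $\langle\cdot\rangle$ for the average over $(S^2,q)$ and $x$ for the position vector of $S^2\subset\mathbb R^3$. The Bondi energy and momentum are [MS1]
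$$E=\langle\mathfrak m\rangle,\qquad P=\langle\mathfrak m x\rangle,\qquad 4\mathfrak m=\theta_1-\vartheta_1-\Delta_q\theta_1+4\operatorname{div}_q\zeta_1 .\tag{4}$$
We use the same definition when $\Lambda<0$. In both cases $E$ is the limit of the Hawking energies
$$\sqrt{\frac{|S_\lambda|}{16\pi}}\Big(1-\frac1{16\pi}\int_{S_\lambda}\big(\mathcal H^2+\tfrac43\Lambda\big)\Big).$$

**Theorem 1.** *Let $\Lambda\le0$. Let $(\gamma,\zeta,\vartheta)$ be smooth null data satisfying (2) and (3), with $\vartheta\le0$ on $S_0$. Put $r_0=\sqrt{|S_0|/4\pi}$. Then $E>|P|$ and*
$$\sqrt{E^2-|P|^2}\ \ge\ \frac{r_0}2+\frac{|\Lambda|}6r_0^3 .$$
*If $\Lambda<0$, equality holds exactly for the data of the spherically symmetric null hypersurface issuing from the horizon of Schwarzschild–anti-de Sitter spacetime.*

No ambient spacetime is needed. For $\Lambda=0$ the Schwarzschild cone attains equality; we do not classify the equality cases there.

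### Previous results

The case $\Lambda=0$ is the null Penrose conjecture. It goes back to Penrose's collapsing shells [Pe] and is stated in this generality in [MS2, Ro]. Ludvigsen and Vickers [LV] announced a proof, in which Bergqvist [Be] found a gap. The best partial results are the following.

- Sauter [Sa] proved it for shear-free vacuum hypersurfaces.
- Alexakis [Al] proved a version for vacuum perturbations of Schwarzschild; see also Le [Le].
- Mars and Soria [MS2] bounded $r_0/2$ by the limiting Hawking energy of a special foliation. That limit need not be a Bondi energy.
- Roesch [Ro] proved it when $\mathcal N$ admits a suitable "doubly convex" foliation.
- Wan and Wang [WW] proved the case of null shells in Minkowski space.

Recent preprints of OpenAI give sharp Penrose inequalities for *spacelike* data with asymptotically flat ends [O1], anti-de Sitter ends [O3], or hyperboloidal ends of Cha–Khuri–Sakovich type [O2]. In the last class the sphere metrics are $r^2q+O(r^{-1})$, so the term $h$ of (3) is absent. These theorems do not treat null data. I know of no earlier null inequality for $\Lambda<0$ without symmetry.

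### Method

As in [CS], we replace mean curvature by the slice-independent quantity $\mathcal H$. This quantity appears in two ways.

1. On $\mathcal N$, the obstruction to making $\mathcal H$ asymptotically constant is the Bondi momentum (§2). When it vanishes, a far sphere can be boosted so that $\mathcal H$ becomes an ordinary mean curvature. It can then be glued to an eventually time-symmetric end of almost the same mass (§3).
2. An explicit shift of $\mathcal H^2$ turns data with $\Lambda<0$ into data with $\Lambda=0$ (§7).

The data built in §3 satisfy a spacelike Penrose inequality (Proposition 4). For those data this also follows from [O1]. We give a full proof in §§4–6, so that Theorem 1 does not depend on that preprint. The coupled system and its lower bound for the conformal factor are adapted from [O1], which builds on Bray and Khuri [BK]. We use a source term without second derivatives, which shortens the analysis, and we finish with $\mu$-bubbles.

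Besides standard elliptic theory and the regularity of perimeter minimizers, we use the following theorem.

**Theorem HI** (Huisken and Ilmanen [HI, Lemma 4.2, Formula 5.8, Lemma 7.4]). *Let $\hat g$ be a smooth metric on $\mathbb R^3$ that is Euclidean up to $O_2(r^{-1})$, with ADM mass $\hat m$. Let $\Omega$ be a bounded smooth outward minimizing domain with connected boundary $\Sigma$. If the scalar curvature is nonnegative outside $\Omega$, then*
$$\hat m\ge\sqrt{\frac{|\Sigma|}{16\pi}}\Big(1-\frac1{16\pi}\int_\Sigma H^2\Big).$$

## 2. Momentum and spacetime mean curvature

We first recall the Lorentz covariance of (4) from [MS1]. The graph $\lambda=u(x)$ has data
$$\vartheta_u=\vartheta-2\Delta u-4\zeta(\nabla u)+\theta|\nabla u|^2,\qquad \zeta_u=\zeta-\tfrac12\gamma'(\nabla u,\cdot),\tag{5}$$
where $\Delta$ and $\nabla$ refer to its induced metric.

Given a future unit timelike vector $(v^0,v)$, put $\tilde\lambda=(v^0-v\cdot x)\lambda$. The metric $(v^0-v\cdot x)^{-2}q$ is unit round, and (5) shows that (3) holds for $\tilde\lambda$. On a level set $\lambda=u$ of $\tilde\lambda$, integration by parts gives
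$$\int\big(\mathcal H^2+\tfrac43\Lambda\big)=16\pi-32\pi\langle\mathfrak m/u\rangle+o(\tilde\lambda^{-1}).$$
Hence the energy in this *frame* is $v^0E-v\cdot P$. Condition (2) says that $(G+\Lambda\langle\cdot,\cdot\rangle)(k,\cdot)$ is nonnegative on past causal vectors, so it holds in every frame.

**Until §7 we take $\Lambda=0$.** Define
$$H_1=\tfrac12(\theta_1+\vartheta_1),\qquad \alpha=\zeta_1+\tfrac14d(\vartheta_1-\theta_1).$$
Then $\mathcal H=2/\lambda+H_1/\lambda^2+o(\lambda^{-2})$. The form $\alpha/\lambda$ is the leading term of the normal connection in the frame aligned, to first order, with the mean curvature vector.

**Lemma 2.** *We have $E\ge0$ and $P=-\frac12\langle H_1x\rangle$. Moreover $\beta:=\alpha+3\,d(P\cdot x)$ is $L^2$-orthogonal to all conformal Killing fields of $q$.*

*Proof.* By (1),
$$(\lambda^2\theta-2\lambda)'=-\tfrac12(\lambda\theta-2)^2-\lambda^2(|\hat\chi|^2+\mathsf A),\qquad \Big(\int_{S_\lambda}\vartheta\Big)'=8\pi-\int_{S_\lambda}(\mathsf C+2|\zeta|^2).$$
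Integrating these with (3) gives $-\theta_1\ge\int_0^\infty\lambda^2\mathsf A\,d\lambda$ and
$$16\pi E=-4\pi\langle\theta_1\rangle-\int_{S_0}\vartheta+\int_0^\infty\!\!\int_{S_\lambda}(\mathsf C+2|\zeta|^2).\tag{6}$$
So $E\ge0$, and $\lambda^2(\mathsf A+\mathsf C)$ is integrable with respect to $d\lambda\,dA_q$.

Let $X$ be a conformal Killing field of $q$. By (1),
$$\Big(\int_{S_\lambda}\zeta(X)\Big)'=\int_{S_\lambda}\Big(\mathsf B(X)+\tfrac12X\theta+\tfrac12\hat\chi:\mathcal L_X\gamma\Big).$$
By (2), $|\mathsf B(X)|\le C\lambda(\mathsf A+\mathsf C)$ for $\lambda\geq1$. The first term therefore has integral $o(L)$ over $[0,L]$. The last integrand is $O(\lambda^{-3})$, because $|\hat\chi|_\gamma=O(\lambda^{-2})$ and the trace-free part of $\mathcal L_X\gamma$ has $\gamma$-norm $O(\lambda^{-1})$.

Integrate over $[0,L]$, divide by $L$, and let $L\to\infty$. This gives
$$\langle\zeta_1(X)\rangle=\tfrac12\langle X\theta_1\rangle .$$
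For Killing $X$ it follows that $\langle\beta(X)\rangle=0$. For $X=\nabla x^i$ it reads $\langle\zeta_1(X)\rangle=\langle\theta_1x^i\rangle$. Substitution in (4) gives $P^i=-\frac12\langle H_1x^i\rangle$. Finally, $\langle\alpha(X)\rangle=\langle H_1x^i\rangle=-2P^i$, while $3\langle X(P\cdot x)\rangle=2P^i$. ∎

By (5), moving the spheres by a fixed function $u(x)$ changes $H_1$ by $-(\Delta_q+2)u$. So $P=0$ exactly when they can be moved to have constant spacetime mean curvature to this order. This is the null counterpart of the balancing in [CS]; compare [KW].

## 3. From null data to asymptotically flat data

For initial data $(g,K)$ put $2\mu=R+(\operatorname{tr}K)^2-|K|^2$ and $J=\operatorname{div}(K-(\operatorname{tr}K)g)$. For a surface $\Sigma$ with outward normal $\nu$ put $\theta_\pm=H\pm\operatorname{tr}_\Sigma K$. Let $g_0$ be the Euclidean metric.

Call smooth data on $[0,\infty)\times S^2$, with leaves $\Sigma_s$, *admissible of mass $m_0$* if:

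- **(a)** $\mu>|J|$ everywhere.
- **(b)** Outside a compact set, $s=r$ is the Euclidean radius, $K=0$, and $g=(1+m_0/2r+O_\infty(r^{-2}))^4g_0$.
- **(c)** $H>0$ and $\theta_->0$ on every leaf, and $\theta_+<0$ on $\Sigma_0$.
- **(d)** For some $0<s_1<s_2$, we have $\operatorname{tr}K>0$ on $\{s\le s_2\}$ and $\theta_+>0$ on $\{s\ge s_1\}$.

**Proposition 3.** *For every $\varepsilon>0$ there are admissible data with $|\Sigma_0|\ge|S_0|-\varepsilon$ and $m_0\le E+\frac32|P|+5\varepsilon$.*

*Proof.* Take $L$ large, so that $\vartheta>0$ for $\lambda\ge L-2$. Put $\delta=1/L$ and $b=\frac\delta4(\vartheta_1-\theta_1)$. Note that $\theta>0$ everywhere, since $\theta'\le0$ and $\theta>0$ near infinity.

**Step 1: tilting $\mathcal N$.** For small $\kappa>0$ and large $Q$, consider on $0\le\lambda\le L$, near $v=0$, the Lorentzian metric
$$4\,d\lambda\,(dv-2v\zeta-\kappa v\,d\lambda)+e^{v(\vartheta-\sqrt\kappa)-Qv^2}\gamma ,$$
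with $\ell=\partial_v$ future directed. On $v=0$ it induces $(\gamma,\zeta,\vartheta-\sqrt\kappa)$, and $\nabla_kk=\kappa k$. The constraint equations with this constant inaffinity show that the components in (1) become
$$\mathsf A_\kappa=\mathsf A+\kappa\theta,\qquad \mathsf B_\kappa=\mathsf B,\qquad \mathsf C_\kappa=\mathsf C+\sqrt\kappa\,\theta-\kappa(\vartheta-\sqrt\kappa).$$
For small $\kappa$, all inequalities in (2) are therefore strict.

On $v=0$ we have $G(\ell,\ell)=2Q-\frac12(\vartheta-\sqrt\kappa)^2$, while $\mathsf D:=G(\ell,\cdot)|_{TS_\lambda}$ is independent of $Q$. For large $Q$ and all $t\in[0,t_*]$, with any fixed $t_*$, we thus have
$$|\mathsf B-t\mathsf D|^2<(\mathsf A_\kappa+t\mathsf C_\kappa)\big(\mathsf C_\kappa+tG(\ell,\ell)\big).$$
This says that $G(t\ell-k,\cdot)$ is strictly positive on future causal vectors, which is an open condition.

Fix $c>2\max\theta+2$. Fix a smooth nondecreasing $\Gamma$ vanishing on $(-\infty,-1]$, with $\Gamma'(0)=1$. For small $\iota>0$ consider the hypersurface
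$$v=\psi:=\iota e^{c\lambda}+\iota^2e^{-2b}\,\Gamma\big((\lambda-L)/\iota^2\big).$$
Here $\psi_\lambda$ is positive and bounded independently of $\iota$; take $t_*$ to be such a bound. Along the hypersurface,
$$-\nabla(v-\psi)=\tfrac12(\psi_\lambda\ell-k)+O(\iota),\qquad \Theta^2:=-|\nabla(v-\psi)|^2=\psi_\lambda-\kappa\psi+O(\iota^2)>0.$$
So it is spacelike, and its data $(g^-,K^-)$ satisfy $\mu>|J|$.

For $\lambda\le L-1$ we have $\Box(v-\psi)=\frac\theta2+\kappa+O(\iota)$. The derivative of $\log\Theta$ along $\nabla(v-\psi)$ is $\frac14(c+2\kappa)+O(\iota)$ there. Hence, on the leaves $\lambda=\text{const}\le L-1$,
$$\operatorname{tr}K^-=\frac{c-2\theta-2\kappa+O(\iota)}{4\Theta}>0,\qquad H=\frac{\theta+O(\iota)}{2\Theta}>0 .$$
As $\iota\to0$, all leaves converge smoothly and uniformly to the $S_\lambda$. Thus $\theta_->0$ everywhere, $\theta_+<0$ at $\lambda=0$, and $\theta_+>0$ for $\lambda\ge L-2$.

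At $\lambda=L$ the future unit normal is $\frac12(e^{-b}\ell-e^bk)+O(\iota)$. Rescale lengths by $\delta$, and take $\kappa$ and then $\iota$ small depending on $L$. The outer boundary $\Sigma$ then has metric $q+\delta h+o(\delta)$ in $C^2$, and
$$H^-=2+\delta H_1+o(\delta),\qquad \operatorname{tr}_\Sigma K^-=o(\delta),\qquad K^-(\nu,\cdot)|_{T\Sigma}=-\delta\alpha+o(\delta).\tag{7}$$
Its mean curvature is now its spacetime mean curvature, to first order.

**Step 2: the end.** Every symmetric tensor on $S^2$ has the form $h=\mathcal L_Wq+2yq$. On $\{r\ge1\}$ choose a decaying function $U$ such that $U+\varepsilon r^{-2}$ is harmonic and
$$2\Delta_qU+4\partial_rU=H_1-3|P|-\varepsilon+(\Delta_q+2)y\qquad\text{at }r=1.\tag{8}$$
This is possible because the boundary operator acts on decaying harmonics of degree $l$ by $-2(l+1)(l+2)$.

Let $Y$ be a vector field supported in $\{r<2\}$ and equal to $W+(y-2U)\partial_r$ at $r=1$. Put
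$$g^+=(1+\delta U)^4g_0+\delta\mathcal L_Yg_0+e_\delta .$$
Here $e_\delta$ is supported in $\{r<2\}$, is $o(\delta)$ in $C^2$, and makes the boundary metric equal to that of $\Sigma$. The first variation of mean curvature and (8) give
$$H^+=2+\delta(H_1-3|P|-\varepsilon)+o(\delta).$$
Average (8) and use $2\langle y\rangle=-\langle\theta_1\rangle$. This shows that the mass of $g^+$ is $\delta(E+\frac32|P|+\frac92\varepsilon)$.

By Lemma 2, both $\beta$ and $d\operatorname{div}_q\beta$ are orthogonal to the conformal Killing fields. They are therefore the $q$-divergences of trace-free symmetric tensors $T_1$ and $T_2$. (A similar correction appears in [O2].) Let $a(r)$ be supported in $\{r<2\}$ with $a(1)=1$, and set
$$\Pi_{rr}=0,\qquad \Pi_{rA}=a\beta_A,\qquad \Pi_{AB}=-(r^2a)'(T_1)_{AB}+\tfrac{ra}2\big((\operatorname{div}_q\beta)q-T_2\big)_{AB}.$$
The components of the Euclidean divergence of $\Pi$ are
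$$r^{-2}a\operatorname{div}_q\beta-r^{-3}q^{AB}\Pi_{AB}\qquad\text{and}\qquad r^{-2}\big((r^2a)'\beta_A+\nabla_q^B\Pi_{AB}\big),$$
and both vanish.

Define $K^+$ by $K^+-(\operatorname{tr}_{g_0}K^+)g_0=-\delta\Pi$. Then $\mu=8\varepsilon\delta r^{-4}(1+o(1))$, while $J$ is $o(\delta)$ and supported in $\{r<2\}$. So $\mu>|J|$, and the coordinate spheres have $\theta_\pm>0$.

Since $|\beta-\alpha|\le3|P|$, (7) gives, for large $L$,
$$H^--H^+>|\mathcal J|,\tag{9}$$
where $\mathcal J$ is the jump of $(K-(\operatorname{tr}K)g)(\nu,\cdot)$ across $\Sigma$. Fix all parameters chosen so far.

**Step 3: smoothing, following Miao [Mi].** Join the pieces using the signed distance $t$ from $\Sigma$, so that $g^\pm=dt^2+\gamma_t^\pm$.

We may assume that the leaves near $\Sigma$ are level sets of $t$. Indeed, on either side they are graphs $t=sF(s,x)$ with $F>0$, where $s=0$ on $\Sigma$. Replace $F$ by $(1-\xi)F+\xi$, where $\xi(s)$ is a cutoff equal to 1 near 0, with small support and $|s\xi'|$ small. The modified leaves still foliate and are $C^2$-close to $\Sigma$, so they have $\theta_\pm>0$.

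Extend both sides smoothly across $t=0$. Let $m_\eta$ be the mollification of $\max(t,0)$ by a standard even kernel of width $\eta$. Use the data
$$\gamma_t=\gamma^-_t+m_\eta(t)\,\frac{\gamma^+_t-\gamma^-_t}{t},\qquad K=K^-+m_\eta'(t)(K^+-K^-).$$
Nothing changes for $|t|\ge\eta$. For $|t|\le\eta$ we have
$$\mu=m_\eta''(H^--H^+)+O(1),\qquad J=m_\eta''\mathcal J+O(1).$$
By (9), $\mu-|J|\ge-C$ there, uniformly in $\eta$. The expansions are convex combinations of the old ones up to $O(\eta)$.

Now replace $(g,K)$ by $(\varphi^4g,\varphi^2K)$, where $\varphi=1-C_1\eta\,\xi_0(t)m_{2\eta}(t)$ and $\xi_0$ is a fixed cutoff equal to 1 near 0. Then $\varphi-1=O(\eta)$ in $C^1$. Up to a positive factor, $\mu-|J|$ changes by $-4\varphi''/\varphi+O(\eta)$.

For large fixed $C_1$ this change exceeds $C$ on $|t|\le\eta$. Elsewhere it is at least $-O(\eta)$ and is supported in a fixed compact set, where $\mu-|J|$ already has a positive lower bound. So (a) holds for small $\eta$. The signs in (c) and (d) persist. Undoing the rescaling finishes the proof. ∎

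**Proposition 4.** *Admissible data satisfy $m_0\ge\sqrt{|\Sigma_0|/16\pi}$.*

The proof occupies §§4–6. The null data do not appear there, and we reuse letters.

## 4. A curvature identity

Let $(g,K)$ be any three-dimensional data and let $N\ge2$. For functions $f$ and $z$ define
$$\phi=\frac2{1+e^{-Nz}},\qquad p=\frac{\partial_z\phi}{\phi}\in(0,N),\qquad \sigma=|\nabla f|,\qquad D=1+\phi^2\sigma^2,$$
$$w=\frac{\phi\nabla f}{\sqrt D},\qquad a=|w|,\qquad d=\frac1D=1-a^2,\qquad A=I-\frac{4+p}{4+pa^2}\,w\otimes w .$$
Let $e$ be the direction of $\nabla f$, chosen arbitrarily where $\nabla f=0$. Let $\perp$ denote its orthogonal complement. Then $A$ is the identity on $\perp$, and its eigenvalue on $e$ is $\chi=4d/(4+pa^2)\in[d/N,d]$. Put
$$B=\frac{\phi\nabla^2f}{\sqrt D}-K,\qquad F=A:B,\qquad Z=4z+\tfrac12\log D,$$
$$u=e^{2z}\phi\sqrt D,\qquad V=uA(\nabla Z-Kw),\qquad \bar g=g+\phi^2\,\mathrm df^2,\qquad \hat g=e^{4z}\bar g .$$

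**Lemma 5.** *The scalar curvature of $\hat g$ satisfies*
$$\tfrac12e^{4z}\hat R=\mu-J(w)+\mathcal T+F\operatorname{tr}K+w(F)-u^{-1}\operatorname{div}V,\qquad \mathcal T\ge\tfrac52|\nabla z|^2_{\bar g}.\tag{10}$$
*At a local minimum of $z$, with a universal constant $C$,*
$$u^{-1}\operatorname{div}V-w(F)\ge-CN\big(a^2F^2+a^2|\mathrm{Ric}|+|K|^2+|K||F|+|\nabla K|\big).\tag{11}$$

*Proof.* Put $u_0=\phi\sqrt D$. In the static spacetime $\bar g-\phi^2\mathrm dt^2$, the slice $t=f$ has metric $g$ and second fundamental form
$$k=\frac{\mathcal L_{u_0w}g}{2u_0}=B+K+p(\nabla z\otimes w+w\otimes\nabla z).$$
Its unit normal $n$ satisfies $\partial_t=u_0(n-w)$. Staticity gives $G(\partial_t,n)=u_0\bar R/2$. Hence $\bar R/2=\mu_k-J_k(w)$, where $\mu_k$ and $J_k$ are the densities of $(g,k)$.

Put $S=k-K$ and $\pi_S=S-(\operatorname{tr}S)g$. Since $u_0^{-1}\operatorname{div}(u_0\pi_Sw)=(\operatorname{div}\pi_S)(w)+\pi_S:k$, we obtain the identity of [BK] in the form
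$$\tfrac12\bar R=\mu-J(w)+\tfrac12\big(|S|^2-(\operatorname{tr}S)^2\big)-u_0^{-1}\operatorname{div}(u_0\pi_Sw).$$
Now use $e^{4z}\hat R=\bar R-8\bar\Delta z-8|\nabla z|_{\bar g}^2$ and $\bar g^{-1}=I-w\otimes w$. With $X=\pi_Sw+4\bar g^{-1}\nabla z$, this gives
$$
\begin{aligned}
\tfrac12e^{4z}\hat R={}&\mu-J(w)+\tfrac12\big(|S|^2-(\operatorname{tr}S)^2\big)+2\pi_S(w,\nabla z)\\
&+4(p+1)|\nabla z|_{\bar g}^2-u^{-1}\operatorname{div}(uX).
\end{aligned}
$$

Write $\nabla z=xe+y$ with $y\perp e$. Put $T=\operatorname{tr}_\perp B$, $j=B_{ee}$ and $m=B_{e\perp}+pay$. Let $B^\circ$ be the trace-free part of $B|_\perp$. Then
$$F=T+\chi j,\qquad S_{ee}=j+2pax,\qquad \pi_Sw=a(m-Te),$$
$$\nabla Z-Kw=Bw+(4+pa^2)\nabla z .$$
Comparing components gives $uX=V-uFw$. Also
$$u^{-1}\operatorname{div}(uw)=\operatorname{tr}K+T+j+2(p+1)ax.$$
Substitution proves the identity in (10), with
$$
\begin{aligned}
\mathcal T={}&\tfrac12|B^\circ|^2+\big[|m|^2+2a\,m\cdot y+4(p+1)|y|^2\big]\\
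&+\big[FT-\tfrac14T^2+\chi j^2+2(p+1)a\chi jx+4(p+1)d\,x^2\big].
\end{aligned}
$$
The first bracket is at least $3|y|^2$. With $x_1=\sqrt d\,x$ and $j_1=\chi j/\sqrt d$, the second equals
$$\tfrac34F^2-\tfrac12\sqrt d\,Fj_1+\tfrac34j_1^2+(p+1)\big(2x_1+\tfrac a2j_1\big)^2 .$$
This is at least $\frac23j_1^2+(2x_1+\frac a2j_1)^2\ge\frac{32}{11}x_1^2$. Since $|\nabla z|^2_{\bar g}=x_1^2+|y|^2$, (10) follows.

Now consider a local minimum of $z$, where $\nabla z=0$ and $\nabla^2z\ge0$. The Gauss equation for the graph of $f$ in $g+\phi^2\mathrm dt^2$ gives there
$$\tfrac12\bar R=\tfrac12R-\mathrm{Ric}(w,w)-pa^2\operatorname{tr}_\perp\nabla^2z+\det(k|_\perp)+d\big(k_{ee}\operatorname{tr}_\perp k-|k_{e\perp}|^2\big),$$
with $k=B+K$. Therefore
$$\tfrac12e^{4z}\hat R\le\tfrac12R+a^2|\mathrm{Ric}|+\tfrac14T^2+d\,jT+C|K|(|F|+d|j|+|K|).$$
On the other hand, $\mathcal T\ge FT-\frac14T^2+\chi j^2$ at this point, so
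$$\mathcal T-\tfrac14T^2-d\,jT\ \ge\ \tfrac12T^2+\chi(1+d-\chi)j^2-(d-\chi)jF .$$
We have $(d-\chi)^2/\chi\le Na^2$ and $d^2/\chi\le N$. Thus $\chi j^2$ absorbs the terms linear in $j$, at the cost $CN(a^2F^2+|K|^2)$. Inserting these bounds in (10) gives (11). ∎

## 5. The deformation

Fix admissible data and $\varepsilon\in(0,1)$. Extend $(g,K)$ smoothly across $\Sigma_0$ over a closed ball, the *core*, to obtain $M\cong\mathbb R^3$. No energy condition is imposed on the core.

Let $t$ be the signed distance from $\Sigma_0$, positive outside. Choose $\delta,t_0>0$ so that $\theta_+\le-3\delta$ on its level sets for $|t|\le2t_0$. Choose a smooth function $y$ equal to $\frac75+t/t_0$ on this collar, with $y\le-\frac12$ further inside. Let $\xi\ge0$ be a cutoff supported in the core and equal to 1 where $y\le\frac65$. Put
$$K_N=K-N^2\xi g,\qquad \omega=e^{-\varepsilon N},\qquad \tau=\omega^{3/2}.$$

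Let $\rho>0$ be smooth on $M$. Outside the core, take it to be a function of $s$ with negative derivative, equal to $r^{-7/8}$ far out. For radial $e$,
$$A:\nabla^2\rho=\tfrac78r^{-23/8}\big(\tfrac{15}8\chi-2+O(r^{-1})\big).$$
Fix $r_1>s_2$ so that, for $r\ge r_1$, this is negative for every $\chi\in(0,1]$ and $K=0$.

Finally, let $\eta(z)\in[0,1]$ be smooth, equal to 1 for $z\le-\varepsilon$ and to 0 for $z\ge-\varepsilon+1/N$.

With $K_N$ in place of $K$ in §4, consider the system
$$F=\tau f,\qquad \operatorname{div}V=u\big(\tau a\sigma-N^6\eta(z)(\rho^4+a^2\rho^2)\big).\tag{12}$$
Note that $w(F)=\tau a\sigma$. Below, $N$ is large. Constants $C$ are independent of $N$, and constants $C_N$ may depend on it.

**Lemma 6.** *System (12) has a smooth solution with $z\ge-\varepsilon$, $|F|\le CN^2$ and $f\to0$ at infinity. The metric $\hat g$ is Euclidean up to $O_2(r^{-1})$, and its mass satisfies*
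$$\hat m\le m_0+CN^{12}\omega^{1/2}.$$

*Proof.* Since $\partial Z/\partial z\ge4$, we may regard $z$ as a smooth function of $(Z,\nabla f)$. We first solve for $(f,Z)$ on the region $M_L$ bounded by $r=L$, with $f=Z=0$ on the boundary. Steps 1–5 give estimates that are uniform in large $L$. They remain valid when $K_N$ is multiplied by any constant in $[0,1]$.

**Step 1: height.** At an interior extremum of $f$ we have $A=I$, so $|\tau f|\le CN^2$. On $r_1\le r\le L$, compare $\pm f$ with $CN^2\tau^{-1}(\rho-\rho(L))$. At a touching point $e$ is radial, so the choice of $r_1$ applies. We obtain
$$|F|\le CN^2\rho,\qquad |f|\le C_N\operatorname{dist}(\cdot,\partial M_L),\qquad \sigma|_{\partial M_L}\le C_NL^{-15/8}.$$
Since $\sqrt D/\phi\ge\frac12$, a similar comparison gives $|f|\le C_Ne^{-cr}$ for a small $c=c(N)>0$.

**Step 2: lower bound for $z$.** On $\partial M_L$ we have $z=-\frac18\log D>-\varepsilon$ for large $L$. At an interior minimum, the right side of (11) is at least $-CN^5(\rho^4+a^2\rho^2)$. If $z\le-\varepsilon$ there, this contradicts (12). Hence $z>-\varepsilon$ and $\omega\le\phi\le2$.

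**Step 3: gradient.** We use the two-point method of Ishii and Lions [IL]. The first equation reads
$$\operatorname{tr}_\perp\nabla^2f+\chi f_{ee}=\frac\sigma a\,(\tau f+A:K_N).$$
Where $\sigma\ge1/\omega$ we have $a^{-1}-1\le2d\le2N\chi$, and so
$$\big|\operatorname{tr}_\perp\nabla^2f+\chi f_{ee}-\sigma(\tau f+\operatorname{tr}_\perp K_N)\big|\le c_N\chi\sigma\tag{13}$$
for some constant $c_N$.

Let $\psi(l)=\beta(1-e^{-c_Nl})$ with $\beta$ large, and fix $l_0$ below the injectivity radius of $M$. Suppose that $f(x_1)-f(x_2)-\psi(l)$, where $l=\operatorname{dist}(x_1,x_2)\le l_0$, has a positive maximum. By Step 1, both points are interior and $0<l<l_0$.

At both points $\sigma=\psi'(l)\ge1/\omega$, and $e$ is tangent to the connecting geodesic. Varying each point along that geodesic gives
$$f_{ee}(x_1)\le-c_N\sigma,\qquad f_{ee}(x_2)\ge c_N\sigma.$$
Varying both along parallel normal fields gives
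$$\operatorname{tr}_\perp\nabla^2f(x_1)-\operatorname{tr}_\perp\nabla^2f(x_2)\le C\sigma l.$$
By (13), $\tau(f(x_1)-f(x_2))\le C_Nl$. For large $\beta$ this contradicts $f(x_1)-f(x_2)>\psi(l)$. Thus $\sigma\le C_N$, and $A$ is uniformly elliptic.

**Step 4: upper bound for $Z$.** The function $ue^{-Z/2}=\phi D^{1/4}$ now lies between positive constants. For $k\ge\frac12\log\sup D$ we have $z>0$, and hence $\operatorname{div}V\ge0$, on $\{Z>k\}$. Testing with $(e^{-k/2}-e^{-Z/2})_+$ gives
$$\int_{Z>k}|\nabla Z|^2\le C_Nv(k),\qquad v(k):=|\{Z>k\}\cap\operatorname{supp}K_N|.$$
The Sobolev inequality on $M$ yields $(k'-k)^6v(k')\le C_Nv(k)^3$ for $k'>k$. By Stampacchia's iteration, $v(k)=0$ for some $k\le C_N$. The displayed inequality then gives $Z\le k$.

**Step 5: regularity.** The second equation now has the form
$$\operatorname{div}(uA\nabla Z)=\operatorname{div}(\text{bounded})+\text{bounded}.$$
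So $Z$ is uniformly Hölder continuous up to the boundary [GT, Theorems 8.24 and 8.29].

Suppose $\max|\nabla^2f|\to\infty$ along a sequence of solutions. Dilate distances and $f$ by this maximum about a point where it is attained, and subtract a constant from $f$. The rescaled functions have bounded gradient and Hessian, so the coefficients are uniformly Hölder. The rescaled $Z$ subconverge to a constant.

By Schauder estimates, a subsequence converges in $C^2_{\rm loc}$ to a non-affine solution, with bounded gradient, of a uniformly elliptic equation
$$\Delta f-c(|\nabla f|^2)\,\nabla^2f(\nabla f,\nabla f)=0$$
with $c$ smooth. Its domain is $\mathbb R^3$, or a half-space on whose boundary $f$ is constant. In the second case the equation forces the second normal derivative to vanish on the boundary, so odd reflection gives an entire $C^2$ solution.

Apply the interior gradient Hölder estimate [GT, Theorem 13.6] to $f(Rx)/R$ and let $R\to\infty$. It shows that $f$ is affine, a contradiction. So $\nabla^2f$ is bounded. Schauder estimates, applied alternately to the two equations, now bound all derivatives of $f$ and $Z$.

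**Step 6: existence.** Given a pair in $C^{1,\alpha}\times C^{0,\alpha}(M_L)$, use it to evaluate $A$, $u$, $w$, $\phi$, $D$ and the source of the second equation. Solve the resulting two linear Dirichlet problems. The solution lies in $C^{2,\alpha}\times C^{1,\alpha}$, so this defines a continuous compact map. Its fixed points are smooth.

Deform this map to zero in two stages. First scale $K_N$ to zero, as in the continuity method of [CS]. Steps 1–5 bound the fixed points during this stage.

Then scale the source of the second equation to zero. During this stage a fixed point has $f=0$ and $\operatorname{div}(u\nabla Z)\le0$. So $Z\ge0$, whence $\eta=0$ and $Z=0$.

The Leray–Schauder theorem [GT, Theorem 11.6] gives a solution on $M_L$. A subsequence converges smoothly on compact sets as $L\to\infty$.

**Step 7: mass.** By Step 1 and interpolation, all derivatives of $f$ decay exponentially, uniformly in $L$. Testing the second equation with $Z$ gives $\int|\nabla Z|^2\le C_N$. So the limit has $Z\in L^6$ with bounded gradient, and $Z\to0$ at infinity.

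Put $\Phi=4\int_0^ze^{2t}\phi(t)\,\mathrm dt$. Far out $\eta=0$, so $V-\nabla\Phi$ and $\Delta\Phi$ decay exponentially with their derivatives. Comparison gives $|\Phi|\le C_N\rho$. Hence $\Delta_{g_0}\Phi=O_1(r^{-31/8})$, and $z=c/r+O_2(r^{-3/2})$ for a constant $c$. Therefore
$$\hat m=m_0+2c=m_0-\frac1{8\pi}\int_M\operatorname{div}V .$$

The integrand can be negative only where $\eta\ne0$. There $z<0$ and $\phi\le6\omega$. Using $\sqrt D\le1+\phi\sigma$ and $ua=e^{2z}\phi^2\sigma$, we get
$$-e^{-2z}\operatorname{div}V\le N^6\phi\rho^4+\phi^2\sigma\,(CN^6\rho^2-\tau\sigma)\le CN^{12}\Big(\omega+\frac{\omega^2}\tau\Big)\rho^4 .$$
Since $\rho^4$ is integrable and $\omega^2/\tau=\omega^{1/2}$, the mass bound follows. ∎

**Lemma 7.** *We have $F>\delta$ on the core, $F\ge-C\omega^{1/4}$ outside it, and $F\le C\omega^{1/4}$ on $\{s\ge s_2\}$.*

*Proof.* Let $b$ be a function whose level sets are the leaves of one of our foliations. At a point where $\nabla f=\nabla b\neq0$, the bounds $\chi\le d$, $1-a\le d$ and $d\le(\omega\sigma)^{-2}$ give
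$$A:\Big(\frac{\phi\nabla^2b}{\sqrt D}-K\Big)=O\Big(\frac{1+|\nabla^2b|/\sigma}{\omega^2\sigma^2}\Big)+\begin{cases}-\theta_+&\text{if $b$ decreases outward,}\\ \ \ \theta_-&\text{if $b$ increases outward.}\end{cases}\tag{14}$$

*The core.* On the union of the core and the collar take $b=2\delta/\tau-\omega^{-y}$. Then $b<f$ at $t=2t_0$. At a positive maximum of $b-f$ we would have $F<2\delta$ and $\nabla^2f\ge\nabla^2b$. There are two cases.

- If $y\le\frac65$, then $\phi|\nabla^2b|/\sqrt D\le\min(2,\sigma^{-1})|\nabla^2b|\le CN$. So $F\ge2N^2-CN$.
- If $y\ge\frac65$, then $\sigma\ge\omega^{-6/5}$, and (14) gives $F\ge3\delta-O(N\omega^{2/5})$.

Both contradict $F<2\delta$. Hence $F\ge2\delta-\omega^{1/10}>\delta$ on the core.

*The lower bound.* On $\{s\ge0\}$ take $b=-\omega^{-5/4}\rho$, which lies below $f$ on $\Sigma_0$. At a positive maximum of $b-f$ we would have $F<0$. But $F>0$ there, by (14) and (c) if $s\le r_1$, and by the choice of $r_1$ otherwise.

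*The upper bound.* On $\{s\ge s_1\}$ take
$$b=\omega^{-5/4}\rho+\omega^{-8/5}(s_2-s)_+^3,$$
which lies above $f$ on $\Sigma_{s_1}$. For $s\le r_1$ the error in (14) is $O(\omega^{3/20})$. At a positive maximum of $f-b$ we would have $F>0$, whereas (d) and the choice of $r_1$ give $F<0$. ∎

By Lemma 7 and (d), $F\operatorname{tr}K\ge-C\omega^{1/4}$ outside the core. This term vanishes off the compact support of $K$. Thus (a), (10) and (12) give, outside the core,
$$\tfrac12e^{4z}\hat R\ge\tfrac12(\mu-|J|)+\tfrac52|\nabla z|^2_{\bar g}.\tag{15}$$
Everywhere we also have
$$\hat g\ge e^{-4\varepsilon}g,\qquad |\nabla F|_{\bar g}=\frac{\tau\sigma}{\sqrt D}\le\omega^{1/2}.\tag{16}$$

## 6. Proof of Proposition 4

Areas, volumes and gradients now refer to $\hat g$ unless marked otherwise.

We use Gromov's $\mu$-bubbles; see [CL, §3]. Let $\mathcal O$ be a compact smooth region containing the core. Let $h\ge0$ be smooth on $M\setminus\mathcal O$, with bounded support, and blowing up like the inverse distance at $\partial\mathcal O$. Then
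$$|\partial\Omega|+\int_{M\setminus\Omega}h$$
has a smooth minimizer among bounded sets $\Omega\supset\mathcal O$. Surfaces parallel to $\partial\mathcal O$ and large coordinate spheres serve as barriers. The boundary $\partial\Omega$ avoids $\mathcal O$ and has $H=h$.

Since $h\ge0$, the set $\Omega$ is outward minimizing. So is its component $\Omega^\circ$ containing the core. Indeed, for $\Omega'\supset\Omega^\circ$, submodularity of perimeter gives $|\partial\Omega'|\ge|\partial(\Omega'\cap\Omega)|\ge|\partial\Omega^\circ|$.

In particular, the complement of $\Omega^\circ$ has no bounded component. As $M\cong\mathbb R^3$, the surface $\Sigma=\partial\Omega^\circ$ is connected. Theorem HI and (15) give
$$\hat m\ge\sqrt{\frac{|\Sigma|}{16\pi}}\Big(1-\frac1{16\pi}\int_\Sigma h^2\Big).\tag{17}$$

Fix a smooth $\psi\ge0$ on $(-\infty,0)$ that vanishes for $t\le-\delta/8$ and equals $-1/t$ near 0. Then $|\psi'|\le C(1+\psi^2)$. Choose regular values $\delta_1\in(\delta/4,\delta/2)$ and $\delta_2\in(3\delta/4,\delta)$ of $F$.

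**A first bubble bounds the area.** Take $\mathcal O=\{F\ge\delta_1\}$ and $h=e^{-2z}\psi(F-\delta_1)$, with minimizer $\Omega_1$. Second variation with unit speed, the Gauss equation and Gauss–Bonnet give
$$\int_{\partial\Omega_1^\circ}\Big(\tfrac12\hat R+\tfrac34h^2-|\nabla h|\Big)\le4\pi .$$
By (15) and (16), $e^{4z}$ times the integrand is at least
$$\tfrac12(\mu-|J|)+\tfrac52|\nabla z|_{\bar g}^2-2\psi|\nabla z|_{\bar g}+\tfrac34\psi^2-\omega^{1/2}|\psi'| .$$
By Lemma 7, $\psi'\neq0$ only where $s\le s_2$, and there $\mu-|J|$ has a fixed positive lower bound. Since $\frac34-\frac25>\frac13$, the expression is at least $\frac13\psi^2$ for large $N$.

Thus $\int_{\partial\Omega_1^\circ}h^2\le12\pi$. By (17) and Lemma 6, $|\partial\Omega_1^\circ|\le C$.

**A second bubble is almost minimal.** Take $\mathcal O=\{F\ge\delta_2\}\cap\Omega_1^\circ$. Let $h=\omega^{1/4}\psi(F-\delta_2)$ in $\Omega_1^\circ$ and $h=0$ outside. This is smooth, because $F<\delta/2$ on $\partial\Omega_1^\circ$.

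Let $\Omega_2$ be the minimizer. Comparison with $\Omega_1^\circ$, together with (16), gives
$$\int_{M\setminus\Omega_2}h\le C,\qquad |\nabla h|\le C(\omega^{3/4}+\omega^{1/4}h^2).$$
Now compare $\Omega_2$ with $\Omega_2\cup\{h^2>t\}$ and integrate over $t>0$. The coarea formula gives
$$\int_{\partial\Omega_2}h^2+\int_{M\setminus\Omega_2}h^3\le\int_{M\setminus\Omega_2}2h|\nabla h|\le C\omega^{3/4}+C\omega^{1/4}\int_{M\setminus\Omega_2}h^3 .$$
So $\int_{\partial\Omega_2}h^2\le C\omega^{3/4}$.

By (c), the $g$-unit normal field of the leaves $\Sigma_s$ has positive divergence. Hence every surface enclosing the core has $g$-area at least $|\Sigma_0|_g$. Combining (16), (17) and Lemma 6,
$$m_0+CN^{12}\omega^{1/2}\ \ge\ e^{-2\varepsilon}\sqrt{\frac{|\Sigma_0|_g}{16\pi}}\,\big(1-C\omega^{3/4}\big).$$
Let $N\to\infty$ and then $\varepsilon\to0$. ∎

## 7. Proof of Theorem 1

**The case $\Lambda=0$.** Propositions 3 and 4 give, in every frame,
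$$E+\tfrac32|P|\ge r_0/2 .$$
By Lemma 2 the energy is nonnegative in every frame, so $E\ge|P|$. If $E=|P|$, there would be frames with both quantities arbitrarily small, contradicting the displayed inequality. So $E>|P|$, and in the rest frame the inequality is the assertion.

**The case $\Lambda<0$.** Work in any frame. As before, $\theta>0$. Let $j=(dA_{\gamma(0)}/dA_{\gamma(\lambda)})^{3/2}\le1$, so that $j'=-\frac32\theta j$. Keep $\gamma$ and $\zeta$, and shift the spacetime mean curvature:
$$\tilde{\mathcal H}^2=\mathcal H^2+\tfrac43\Lambda(1-j),\qquad\text{that is,}\qquad \tilde\vartheta=\vartheta+\frac{4\Lambda}3\,\frac{1-j}\theta .$$
This leaves $\mathsf A$, $\mathsf B$ and $\vartheta|_{S_0}$ unchanged. By (1),
$$\tilde{\mathsf C}=\mathsf C-2\Lambda+\frac{4|\Lambda|}3(1-j)\,\frac{|\hat\chi|^2+\mathsf A}{\theta^2}\ \ge\ \mathsf C-2\Lambda.\tag{18}$$
So the new data satisfy (2) with zero cosmological constant.

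Write $dA_{\gamma(0)}=R^2dA_q$, so that $\langle R^2\rangle=r_0^2$. Then $j/\theta=R^3/(2\lambda^2)+o(\lambda^{-2})$. The new data therefore satisfy (3) with zero cosmological constant and $\tilde\vartheta_1=\vartheta_1-\frac23\Lambda R^3$. By the case already proved and Hölder's inequality,
$$E=\tilde E+\frac{|\Lambda|}6\langle R^3\rangle\ \ge\ \frac{r_0}2+\frac{|\Lambda|}6r_0^3 .$$
This holds in every frame. Hence $(E,P)$ is future timelike and its length obeys the same bound.

**Equality for $\Lambda<0$.** In the rest frame we must have $R\equiv r_0$ and $\tilde E=r_0/2$.

Suppose the last summand in (18) is positive somewhere. Choose a nonzero, smooth, compactly supported $c\ge0$ below it, and add $\big(\int_0^\lambda c\,dA_\gamma\,d\lambda\big)/dA_\gamma$ to $\tilde\vartheta$. This lowers $\tilde{\mathsf C}$ by $c$ and preserves the hypotheses. By (6) it strictly lowers $\tilde E$, contradicting the case $\Lambda=0$.

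Hence $\hat\chi=0$ and $\mathsf A=0$, which gives $\gamma=(\lambda+r_0)^2q$ and $\theta_1=-2r_0$. Now (6) forces $\vartheta|_{S_0}=0$, $\zeta=0$ and $\mathsf C=2\Lambda$. Integrating the last equation of (1), with $r=\lambda+r_0$, gives
$$\vartheta=\frac2r\Big(1-\frac{2E}r-\frac{\Lambda r^2}3\Big).$$
These are the Schwarzschild–anti-de Sitter data, and they attain equality. ∎
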